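\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\centerline{\Large A Note on Generators of Topological Full Groups}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract: } Let $G$ be the alternating full group of a minimal pseudogroup with comparison on the Cantor set, and suppose that $G$ is finitely generated. We prove that the least number of generators of $G$ is $\max\{2,\lfloor c\rfloor+1\}$, where $c$ is the cost of the pseudogroup. We also prove that $G$ has infinite spread exactly when $c\le 1$. Hence the simple amenable group attached to any infinite minimal subshift is generated by two elements, one of which may be any nontrivial element, and Thompson's group $V$ has infinite spread.

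\section{Introduction}

Topological full groups are one of the main sources of infinite simple groups. H. Matui \cite{Ma1} proved that the commutator subgroup of the topological full group of an infinite minimal subshift is simple and finitely generated. K. Juschenko and N. Monod \cite{JM} proved that it is amenable, which gave the first finitely generated infinite simple amenable groups. V. Nekrashevych \cite{Ne} placed these groups, together with Thompson's group $V$ and its relatives, in the class of alternating full groups.

Every finite simple group is generated by two elements, and one would like to know how far this extends to the groups above. We write $\rank(G)$ for the least number of generators of a group $G$. C. Bleak, L. Elliott and J. Hyde \cite{BEH} showed that finitely generated simple \emph{vigorous} groups have rank two. Such groups compress clopen sets into arbitrarily small ones, so they preserve no probability measure. The generating sets found in \cite{Ma1,Ne} grow with the dynamical system. Some 2-generated infinite simple amenable groups were constructed by S. Kionke and E. Schesler \cite{KS}. To our knowledge, however, it has been open whether the groups of Matui and Juschenko--Monod all have rank two, or even bounded rank.

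We determine the rank for every minimal system with comparison, whether or not it has an invariant measure. The answer is given by a topological form of the cost of G. Levitt \cite{Le} and D. Gaboriau \cite{Ga}. The definitions are in section 2, and the result is as follows (see Theorem 4.3).

\vspace{0.2cm}
\noindent\textbf{Theorem: } Let $\cS$ be a minimal pseudogroup with comparison on the Cantor set. If its alternating full group $G$ is finitely generated, then
$$\rank(G)=\max\{2,\lfloor\cost(\cS)\rfloor+1\}.$$

\vspace{0.2cm}
The closest earlier result is a theorem of F. Le Ma\^itre \cite{LM}. It says that $\lfloor\cost\rfloor+1$ is the least number of generators of a \emph{dense} subgroup of the full group of an ergodic measure preserving equivalence relation. In our problem no closure is taken and no null set may be ignored. The same elements must work for all invariant measures, and they must also recover every clopen set.

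Next we turn to a stronger property. A group $G$ is \emph{$\frac32$-generated} if every nontrivial element belongs to a generating pair. Following \cite{BW}, it has \emph{infinite spread} if for any nontrivial $g_1,\ldots,g_k\in G$ there is a single $h\in G$ with $\langle g_i,h\rangle=G$ for all $i$. The following results are known.
\begin{enumerate}
\item Finite simple groups are $\frac32$-generated (\cite{GK}).
\item Finitely generated simple groups need not be 2-generated (\cite{Gu}, \cite{OT}).
\item Thompson's group $V$, the simple Higman--Thompson groups and the Brin--Thompson groups are $\frac32$-generated (\cite{DH}).
\item Finitely generated simple vigorous groups are $\frac32$-generated (\cite{BDHH}).
\end{enumerate}
The spread of $V$ is one of the problems raised in this line of work; see \cite{DH} and the survey \cite{Ha}. Our second result is a characterization (see Theorem 5.1).

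\vspace{0.2cm}
\noindent\textbf{Theorem: } Under the same hypotheses, $G$ is $\frac32$-generated if and only if $G$ has infinite spread, if and only if $\cost(\cS)\le1$.

\vspace{0.2cm}
The cost condition holds for all infinite minimal subshifts, for all almost finite groupoids, and for $V$ (see Corollary 5.1).

Our method comes from C$^*$-algebras. W. Li and J. Shen \cite{LS}, extending work of C. Olsen and W. Zame \cite{OZ}, proved that unital separable approximately divisible C$^*$-algebras are singly generated. They move the generators into a small corner and store the resulting pieces in different superdiagonal positions of a large matrix algebra. Distinct eigenvalues then allow the matrix units, and with them the pieces, to be recovered. We follow this plan. Towers of clopen sets replace matrix units, a twisted cycle replaces the superdiagonal element, and coprime orders replace distinct eigenvalues. Coprime orders are used for the same purpose in \cite{LM}. We also borrow Gaboriau's induction formula \cite{Ga}, the calculus of 3-cycles from \cite{Ma1,Ne}, and B. Miller's lower bound by the cost (see \cite{KT}).

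Section 2 fixes the notation and collects some lemmas on towers. Section 3 counts the generators of a corner and shows how to recover them from a tower. The rank is computed in section 4, and the spread is treated in section 5.

\section{Notation and preliminaries}

Throughout, $X$ is the Cantor set.

\begin{definition}
A \emph{pseudogroup} on $X$ is a set $\cS$ of homeomorphisms between clopen subsets of $X$ that contains the identity and is closed under composition, inversion, restriction to clopen sets, and unions of two maps with disjoint domains and disjoint ranges. It is \emph{minimal} if every orbit is dense. For a clopen set $U$, let $\cS_U$ consist of the members of $\cS$ with domain and range inside $U$. Let $[\cS_U]$ be the group of those with domain and range equal to $U$.
\end{definition}

A group action on $X$ defines the pseudogroup of maps that agree locally with group elements. An \'etale groupoid with unit space $X$ defines a pseudogroup through its compact open bisections. The group $[\cS_X]$ is the topological full group.

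From now on $\cS$ is a minimal pseudogroup. Every orbit then meets every nonempty open set in infinitely many points. A \emph{copy} of a clopen set $A$ is the range of a specified member of $\cS$ with domain $A$.

Let $\cM$ be the compact, possibly empty, set of $\cS$-invariant Borel probability measures. \emph{A relation involving $\mu$ is asserted for all $\mu\in\cM$}, and it is vacuous if $\cM=\emptyset$. By compactness, strict inequalities between measures of clopen sets hold with a uniform gap. By minimality, the measure of a nonempty clopen set is bounded away from zero. Every point has clopen neighborhoods of uniformly small measure, since it has neighborhoods with any given number of disjoint copies.

\begin{definition}
A \emph{tower} with base $U$ and finite index set $\Omega$ is a family $(\alpha_i)_{i\in\Omega}$ in $\cS$ with common domain $U$ and pairwise disjoint ranges. These ranges are its \emph{levels}, and $|\Omega|$ is its \emph{height}. We write $(u,i)$ for $\alpha_i(u)$ and $U\times\Omega$ for the union of the levels.

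For a permutation $\sigma$ of $\Omega$ and a clopen set $W\subseteq U$, let $\sigma_W$ send $(u,i)$ to $(u,\sigma i)$ for $u\in W$ and fix all other points of $X$. For $\gamma\in[\cS_U]$, let $\gamma^{(i)}$ send $(u,i)$ to $(\gamma u,i)$ and fix all points outside the $i$-th level.

The \emph{alternating full group} $G$ of $\cS$ is generated by the \emph{3-cycles} $(1\,2\,3)_U$ of all towers of height three. For a clopen set $Y$, let $G_Y$ be the subgroup generated by the 3-cycles whose levels lie in $Y$.
\end{definition}

Note that $\sigma_W\in G$ whenever $\sigma$ is even, and that $gG_Yg^{-1}=G_{gY}$ for $g\in G$. If $\sigma$ is a cycle on all of $\Omega$, we call $\sigma_U$ a \emph{rotation} of the tower.

\begin{definition}
A map $\varphi\in\cS$ is \emph{locally a word} in a set $\Phi\subseteq\cS$ if, near each point of $\dom\varphi$, it agrees with a possibly empty product of members of $\Phi$ and their inverses. A set $\Phi\subseteq\cS_U$ \emph{spans} $\cS_U$ if every member of $\cS_U$ is locally a word in $\Phi$. Put
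$$\cost(\cS)=\inf_{\Phi}\ \sup_{\mu\in\cM}\ \sum_{\varphi\in\Phi}\mu(\dom\varphi),$$
where $\Phi$ runs over the finite sets that span $\cS$, and $\sup\emptyset=0$.
\end{definition}

\begin{definition}
The pseudogroup $\cS$ has \emph{comparison} if, whenever $A$ and $B$ are clopen, $B\neq\emptyset$ and $\mu(A)<\mu(B)$, the set $B$ contains a copy of $A$.
\end{definition}

The next proposition is needed only for corollaries and examples.

\begin{proposition}\label{nek}
(\cite{Ne}) The group $G$ is simple. If $\cS$ comes from a minimal subshift over a finitely generated group, then $G$ is finitely generated.
\end{proposition}

\begin{lemma}\label{span}
The group $G$ spans $\cS$. If $V$ is a nonempty proper clopen subset of $X$, then the $G$-translates of $V$ generate the Boolean algebra of all clopen sets.
\end{lemma}

\begin{proof}
Let $\varphi\in\cS$ and $\varphi x\neq x$. Choosing a third point of the orbit, we find a 3-cycle that agrees with $\varphi$ near $x$ and fixes any given point other than $x$ and $\varphi x$. If $\varphi x=x$, then near $x$ we write $\varphi=(\varphi\psi^{-1})\psi$ with $\psi x\neq x$. This proves the first statement.

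Given $x\neq y$, we can now move $x$ into $V$ while fixing $y$, and then move $y$ out of $V$ while fixing the image of $x$. So the translates of $V$ separate points, and the second statement follows by compactness.
\end{proof}

\begin{lemma}\label{castle}
Let $Z$ be a nonempty clopen set.
\begin{enumerate}
\item If $a,a'$ are coprime positive integers, then $Z$ is a disjoint union of a tower of height $a$ and a tower of height $a'$, one of which may be empty.
\item For $N\ge1$ and $\varepsilon>0$, we can write $Z=(Z^0\times\{1,\ldots,N\})\sqcup R$, where $Z^0\neq\emptyset$ is the first level, $\mu(R)\le\varepsilon\mu(Z)$, and $Z^0$ contains a copy of $R$.
\item If $Z_1,\ldots,Z_k$ are disjoint nonempty clopen subsets of $Z$ and $K\ge1$, there is $s\in G_Z$ of finite order prime to $K$ such that every $s$-orbit in $Z$ meets every $Z_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_1,\ldots,Z_k$ be as in (3); for (1) and (2) take $k=1$ and $Z_1=Z$. Fix $L\geq 1$. There is a tower with a nonempty base $W$ that has $L$ levels in each $Z_j$ and no other levels. By minimality and compactness, the rest of $Z$ is a finite disjoint union of copies of clopen subsets of $W$. Cut $W$ into the atoms determined by these subsets. This partitions $Z$ into finitely many towers, each with at least $L$ levels in each $Z_j$. Note also that disjoint towers of equal height combine into one tower, whose base is the union of their first levels.

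For (1), take $L\ge aa'$ and cut each tower into towers of heights $a$ and $a'$. For (2), take $L\ge\max\{N^2,N/\varepsilon\}$ and cut each tower into at least $N$ towers of height $N$ and fewer than $N$ remaining levels.

For (3), take $L\ge3k+4K$. Each height $\ell$ is a sum of two or three integers that are at least $k$ and prime to $2K$. Indeed, if $\ell$ is odd, first subtract an integer in $[k,k+2K)$ congruent to $1$ modulo $2K$. For the even number $\ell'$ that remains, the Chinese remainder theorem gives $\ell_1\in[k,k+2K)$ with both $\ell_1$ and $\ell'-\ell_1$ prime to $2K$. Split each tower into towers of these heights, each with a level in every $Z_j$. Let $s$ be the product of their rotations. The heights are odd, so $s\in G_Z$.
\end{proof}

\begin{lemma}\label{embed}
Suppose $\cS$ has comparison.
\begin{enumerate}
\item Let $A_1,\ldots,A_r,B$ be clopen sets with $\sum_i\mu(A_i)<\mu(B)$, and let $y\in B$. Then $B\setminus\{y\}$ contains pairwise disjoint copies of $A_1,\ldots,A_r$.
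\item If the domain and the range of $\psi\in\cS_U$ are proper subsets of $U$, then $\psi$ extends to an element of $[\cS_U]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Remove from $B$ a clopen neighborhood of $y$ so small that the rest is nonempty and has measure greater than $\mu(A_1)$. Place a copy of $A_1$ in the rest. Then repeat the argument with the complement of this copy in $B$.

(2) Put $A=\dom\psi$ and $B=\ran\psi$. Partition $A$ into clopen sets $A_1,\ldots,A_r$ with $2\mu(A_j)<\mu(U\setminus A)=\mu(U\setminus B)$. Suppose that $f\in[\cS_U]$ agrees with $\psi$ on $A'=A_1\cup\cdots\cup A_{j-1}$.

By (1), there is a copy $P_1$ of $A_j$ in $f(U\setminus A)$ that misses some point of $U\setminus B$. There is then a copy $P_2$ of $A_j$ in $(U\setminus B)\setminus P_1$. In the list $fA_j,P_1,P_2,\psi A_j$ of copies of $A_j$, consecutive terms are disjoint, and all terms miss $\psi A'$. Follow $f$ by the three involutions that exchange consecutive terms, in order. The result agrees with $\psi$ on $A'\cup A_j$. Induction on $j$ finishes the proof.
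\end{proof}

\begin{lemma}\label{glue}
If the clopen sets $Y$ and $Y'$ intersect, then $G_Y$ and $G_{Y'}$ generate $G_{Y\cup Y'}$.
\end{lemma}

\begin{proof}
Let $(1\,2\,3)_W$ be a 3-cycle with levels in $Y\cup Y'$, and let $u\in W$. Over a sufficiently small clopen neighborhood $W'$ of $u$, each of the three levels lies in $Y$ or in $Y'$, and we can add six new levels inside $Y\cap Y'$. Assign two new levels to each old level $a$, and let $t_a$ be a 3-cycle on these three levels. Each $t_a$ lies in $G_Y$ or $G_{Y'}$, and $t_1t_2t_3$ conjugates $(1\,2\,3)_{W'}$ into $G_Y$. The same holds for clopen subsets of $W'$, and $W$ is a finite disjoint union of such sets.
\end{proof}

\section{Generators of a corner}

In this section we bound the number of elements needed to describe the corner $\cS_U$. We then show that a subgroup of $G$ which holds these elements in a tower over $U$ contains every 3-cycle of that tower.

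\begin{definition}
Let $V$ be a nonempty proper clopen subset of a clopen set $U$. A subgroup $\Lambda$ of $[\cS_U]$ is \emph{complete for $V$} if $\Lambda$ spans $\cS_U$ and the $\Lambda$-translates of $V$ generate the Boolean algebra of all clopen subsets of $U$.
\end{definition}

The first lemma is the clopen version of the induction formula in \cite{Ga}.

\begin{lemma}\label{induce}
Let $\Phi$ be a finite set that spans $\cS$, and let $U$ be a nonempty clopen set. Then $\cS_U$ is spanned by a finite set $\Psi$ with
$$\sum_{\psi\in\Psi}\mu(\dom\psi)\le\sum_{\varphi\in\Phi}\mu(\dom\varphi)-1+\mu(U).$$
\end{lemma}

\begin{proof}
Let $X_n$ be the clopen set of points that are carried into $U$ by a word of length at most $n$ in $\Phi$. By minimality and compactness, $X_n=X$ for some $n$. For $x\in X_n\setminus X_{n-1}$ with $n\geq1$, choose in a locally constant way $\varphi\in\Phi$ and a sign such that $p(x)=\varphi^{\pm1}(x)$ lies in $X_{n-1}$. Mark the pair $(\varphi,x)$ if the sign is $+$, and the pair $(\varphi,p(x))$ otherwise.

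A marked pair $(\varphi,y)$ determines $x$, since $x$ is whichever of $y$ and $\varphi y$ is farther from $U$. Hence the clopen sets $D_\varphi=\{y:(\varphi,y)\mbox{ is marked}\}$ satisfy $\sum_\varphi\mu(D_\varphi)=1-\mu(U)$.

Let $r(x)$ be the first of the points $x,p(x),p^2(x),\ldots$ that lies in $U$. Then $r$ agrees locally with members of $\cS$, it is the identity on $U$, and $r\varphi=r$ on $D_\varphi$. Cut each $\dom\varphi\setminus D_\varphi$ into finitely many clopen sets $E$ such that $r|_E$ and $r|_{\varphi E}$ belong to $\cS$. Let $\Psi$ consist of the maps $r\varphi(r|_E)^{-1}$. The required inequality holds.

Consider a word in $\Phi$ that carries a point of $U$ into $U$. Insert $r$ and its local inverse between consecutive letters. Near the relevant point, each letter becomes the identity, a member of $\Psi$, or the inverse of one. So $\Psi$ spans $\cS_U$.
\end{proof}

The domains in $\Psi$ may overlap heavily. The next lemma spreads them out at the price of two extra generators.

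\begin{lemma}\label{pack}
Suppose $\cS$ has comparison and $U$ is a nonempty clopen set. Let $m\ge1$, and let $\Psi$ be a finite set that spans $\cS_U$, with $\sum_{\psi\in\Psi}\mu(\dom\psi)<m\mu(U)$. Then $\cS_U$ is spanned by $m+2$ elements of $[\cS_U]$.
\end{lemma}

\begin{proof}
Use Lemma \ref{castle}(2) to cut each domain into $m$ pieces of nearly equal measure. We may thus assume that $\Psi=\Psi_1\cup\cdots\cup\Psi_m$ and that, for some $\delta>0$,
$$\sum_{\psi\in\Psi_j}\mu(\dom\psi)\le(1-\delta)\mu(U)\qquad(1\le j\le m).$$
The domains of the members of $\Psi_j$ form an indexed family of sets, and so do their ranges. This gives $2m$ families with, say, $r$ members in all. Put $N=4r$, and choose $\varepsilon>0$ with $(1/N+\varepsilon)(1-\delta)<(1-\varepsilon)/N$.

Apply Lemma \ref{castle}(2) to each atom of the Boolean algebra that these $r$ sets generate in $U$. We obtain
$$U=(U^0\times\{1,\ldots,N\})\sqcup R$$
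and a map $\rho\in\cS$ from $R$ into the first level $U^0$. Each member $A$ of a family has the form $(A^0\times\{1,\ldots,N\})\sqcup R_A$, where $A^0\subseteq U^0$, $R_A\subseteq R$ and $\mu(R_A)\le\varepsilon\mu(A)$. Summing over one family gives
$$\sum_A\bigl(\mu(A^0)+\mu(R_A)\bigr)\le\Bigl(\frac1N+\varepsilon\Bigr)(1-\delta)\mu(U)<\frac{1-\varepsilon}N\mu(U)\le\mu(U^0).$$
By Lemma \ref{embed}(1), there are maps $\kappa_A:A^0\to U^0$ and $\lambda_A:R_A\to U^0$ in $\cS$ whose ranges, within each family, are pairwise disjoint and do not cover $U^0$. Define $\iota_A:A\to U$ by
$$\iota_A(u,l)=(\kappa_Au,l)\quad(u\in A^0),\qquad\iota_A(x)=(\lambda_Ax,1)\quad(x\in R_A).$$
Within each family, the ranges of the $\iota_A$ are pairwise disjoint and do not cover $U$.

Let $\gamma\in[\cS_U]$ cyclically permute the points $(u,1),\ldots,(u,N)$, followed by $\rho^{-1}(u)$ when that point exists. List the maps $\kappa_A$ and $\lambda_A\rho^{-1}$ as $\theta_1,\ldots,\theta_{2r}$. Let $\gamma'\in[\cS_U]$ be the involution that exchanges $(u,2l-1)$ with $(\theta_lu,2l)$ for $1\le l\le2r$ and $u\in\dom\theta_l$. The map $\rho$ and the maps between levels are locally powers of $\gamma$. So every $\theta_l$, and hence every $\iota_A$, is locally a word in $\{\gamma,\gamma'\}$.

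Finally, the maps $\iota_{\ran\psi}\,\psi\,\iota_{\dom\psi}^{-1}$ with $\psi\in\Psi_j$ have disjoint domains and disjoint ranges. By Lemma \ref{embed}(2), their union extends to some $\gamma_j\in[\cS_U]$. Then $\psi=\iota_{\ran\psi}^{-1}\gamma_j\iota_{\dom\psi}$ for $\psi\in\Psi_j$. Therefore $\gamma,\gamma',\gamma_1,\ldots,\gamma_m$ span $\cS_U$.
\end{proof}

\begin{lemma}\label{boole}
Suppose $\cS$ has comparison and $G$ is finitely generated. Let $\Lambda_0\subseteq[\cS_U]$ be a subgroup that spans $\cS_U$, and let $V$ be a nonempty proper clopen subset of $U$. Then $\Lambda_0$ and three further elements of $[\cS_U]$ generate a subgroup that is complete for $V$.
\end{lemma}

\begin{proof}
We first find a finite clopen partition $\mathcal P$ of $U$ whose $\Lambda_0$-translates generate all clopen subsets of $U$. Let $S$ be a finite symmetric generating set of $G$. Choose a finite clopen partition $(X_a)$ of $X$ and maps $r_a:X_a\to U$ in $\cS$, one of which is the identity of $U$. For $s\in S$, each map $r_bsr_a^{-1}$ lies in $\cS_U$. It is therefore a finite union of restrictions of elements of $\Lambda_0$ to clopen sets. Let $\mathcal P$ be the partition generated by these clopen sets and by the sets $r_aX_a$ and $r_a(V\cap X_a)$.

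Let $\mathfrak B$ be the Boolean algebra generated by the $\Lambda_0$-translates of $\mathcal P$. The clopen sets $W\subseteq X$ with $r_a(W\cap X_a)\in\mathfrak B$ for all $a$ form a Boolean algebra. It contains $V$, and it is invariant under $S$ by the choice of $\mathcal P$. By Lemma \ref{span} it contains every clopen set. Hence $\mathfrak B$ contains every clopen subset of $U$.

Now apply Lemma \ref{castle}(1) to each member of $\mathcal P$. This partitions $U$ into towers of distinct prime heights, each inside a member of $\mathcal P$. Take the primes so large that the union $W$ of the first levels satisfies $\mu(W)<\mu(V)$ and $\mu(W)<\mu(U\setminus V)$. Let $\gamma$ be the product of the rotations of these towers. Let $\gamma'$ exchange $W\cap V$ with a copy in $U\setminus V$, and let $\gamma''$ exchange $W\setminus V$ with a copy in $V$. Then
$$W=(V\setminus\gamma'V)\cup(\gamma''V\setminus V).$$
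The rotation $\gamma_E$ of each single tower $E$ is a power of $\gamma$, and $\gamma_EW\setminus W$ is a level of $E$. So the Boolean algebra generated by the translates of $V$ under $\langle\Lambda_0,\gamma,\gamma',\gamma''\rangle$ contains all levels of all these towers. It therefore contains $\mathcal P$, and hence all clopen subsets of $U$.
\end{proof}

\begin{theorem}\label{corner}
Suppose $\cS$ has comparison, $G$ is finitely generated, and $\cost(\cS)<1+\tau$ with $\tau>0$. Let $n\geq1$, let $U$ be a clopen set with $\mu(U)\ge1/(n+1)$, and let $V$ be a nonempty proper clopen subset of $U$. Then some subgroup of $[\cS_U]$ with at most $\tau(n+1)+7$ generators is complete for $V$.
\end{theorem}

\begin{proof}
Put $m=\lfloor\tau(n+1)\rfloor+2$. Lemma \ref{induce} gives a finite set $\Psi$ that spans $\cS_U$ and satisfies
$$\sum_{\psi\in\Psi}\mu(\dom\psi)\le\tau+\mu(U)<m\mu(U).$$
Lemmas \ref{pack} and \ref{boole} now give a complete subgroup with $m+5$ generators.
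\end{proof}

Let $U\times\Omega$ be a tower. We say that $y\in G$ \emph{stores} $\gamma\in[\cS_U]$ if there are distinct $i,i',l,l'\in\Omega$ such that $y(u,i)=(\gamma u,i')$ for all $u\in U$, and $y$ fixes the levels $l$ and $l'$ pointwise.

\begin{theorem}\label{unpack}
Let $T=U\times\Omega$ be a tower with $|\Omega|\ge9$, and let $\Lambda\subseteq[\cS_U]$ be complete for $V$. Suppose that a subgroup $H$ of $G$ contains $\Alt(\Omega)_V$ and $\Alt(\Omega)_{U\setminus V}$. Suppose also that each member of some generating set of $\Lambda$ is stored by an element of $H$. Then $G_T\subseteq H$.
\end{theorem}

\begin{proof}
Note that $\Alt(\Omega)_U\subseteq H$.

\begin{claim}\label{conj}
Let $z\in H$ fix the level $l$ pointwise. If $i\neq l$ and $\lambda\in\Lambda$, then $\lambda^{(i)}z(\lambda^{(i)})^{-1}$ belongs to $H$ and fixes the level $l$ pointwise.
\end{claim}

{\it Proof of the claim.} Let $y\in H$ store a generator $\gamma$, by means of the levels $j,j',k,k'$. Put $\sigma=(j'\ k\ k')$. Then
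$$y\,(j\ k\ k')_U\,y^{-1}=\gamma^{(j')}\sigma_U(\gamma^{(j')})^{-1}=\gamma^{(j')}(\gamma^{-1})^{(k)}\sigma_U.$$
So $\gamma^{(j')}(\gamma^{-1})^{(k)}\in H$. Since $\Alt(\Omega)$ is doubly transitive, $\gamma^{(i)}(\gamma^{-1})^{(l)}\in H$ as well. The factor $(\gamma^{-1})^{(l)}$ commutes with $z$. This proves the claim for $\lambda=\gamma^{\pm1}$, and the general case follows by iteration.

\begin{claim}\label{local}
$\Alt(\Omega)_W\subseteq H$ for every clopen set $W\subseteq U$.
\end{claim}

{\it Proof of the claim.} Let $\mathfrak B$ be the family of sets $W$ with this property. It is closed under complements in $U$. It is closed under intersections, because $[\sigma_W,\sigma'_{W'}]=[\sigma,\sigma']_{W\cap W'}$ and $\Alt(\Omega)$ is perfect. If $W\in\mathfrak B$ and $\lambda\in\Lambda$, then conjugation by $\lambda^{(i)}\lambda^{(j)}\lambda^{(k)}$ carries $(i\ j\ k)_W$ to $(i\ j\ k)_{\lambda W}$. By Claim \ref{conj}, $\lambda W\in\mathfrak B$. Since $V\in\mathfrak B$ and $\Lambda$ is complete for $V$, the claim follows.

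\vspace{0.2cm}
Now let $t$ be a 3-cycle with levels in $T$. After cutting its base into pieces, we may assume that each level of $t$ lies in one level of $T$. At least six levels of $T$ miss the support of $t$. Using two of them for each level of $t$, and conjugating by elements given by Claim \ref{local}, we may assume that the levels of $t$ lie in three different levels $i_1,i_2,i_3$ of $T$.

The tower that defines $t$ then has the form $u\mapsto(\theta_au,i_a)$, $a=1,2,3$, where $\theta_1,\theta_2,\theta_3\in\cS_U$ have a common domain $W$. Since $\Lambda$ spans $\cS_U$, we may cut $W$ once more and assume that $\theta_a=\lambda_a|_W$ with $\lambda_a\in\Lambda$. So $t$ is the conjugate of $(i_1\ i_2\ i_3)_W$ by $\lambda_1^{(i_1)}\lambda_2^{(i_2)}\lambda_3^{(i_3)}$. The two claims give $t\in H$.
\end{proof}

\section{Rank of alternating full groups}

In this section we prove the formula for $\rank(G)$.

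\subsection{Preliminaries}

Let $i_0,\ldots,i_{b-1}$ be distinct levels of a tower with base $U$, where $b$ is odd. Given $\gamma_1,\ldots,\gamma_{b-1}\in[\cS_U]$, define the \emph{twisted cycle} $w$ by
$$w(u,i_{j-1})=(\gamma_ju,i_j)\quad(1\le j<b),\qquad w(u,i_{b-1})=((\gamma_{b-1}\cdots\gamma_1)^{-1}u,i_0),$$
with $w$ fixing all other points. It is the rotation of the tower formed by the maps $u\mapsto(\gamma_j\cdots\gamma_1u,i_j)$. So it belongs to $G$ and has order $b$. If the original tower has two more levels, then $w$ stores all of $\gamma_1,\ldots,\gamma_{b-1}$. This is our counterpart of the superdiagonal element in \cite{LS}.

We will use Jordan's theorem \cite[Theorem 3.3E]{DM}: a primitive permutation group of degree $n$ that contains a cycle of prime length at most $n-3$ contains the alternating group.

\begin{lemma}\label{jordan}
Let $U\times\Omega$ be a tower and $W\subseteq U$ a clopen set. Let $\pi$ be a cycle on a set $C\subseteq\Omega$ of prime cardinality $p$. Let $\rho$ be a cycle in $\Omega$ of odd prime length $q\le p-3$ whose support meets $C$. Then $\langle\pi_U,\rho_W\rangle$ contains $\Alt(C)_W$.
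\end{lemma}

\begin{proof}
Let $\Omega'$ be the union of the two supports. The group $\langle\pi,\rho\rangle$ is transitive on $\Omega'$. It is primitive, because it contains a cycle of prime length $p>|\Omega'|/2$. By Jordan's theorem it equals $\Alt(\Omega')$. Conjugating $\rho_W$ by words in $\pi_U$ and $\rho_W$, we obtain $(\sigma\rho\sigma^{-1})_W$ for all $\sigma\in\Alt(\Omega')$. These elements generate $\Alt(\Omega')_W$, since $\Alt(\Omega')$ is simple.
\end{proof}

\subsection{Upper bound of the rank}

\begin{theorem}\label{upper}
Suppose $\cS$ has comparison and $G$ is finitely generated. Let $d\ge1$ be an integer with $\cost(\cS)<d+1$. Then, for every sufficiently large prime $p$, the group $G$ is generated by $d+1$ elements of finite order, the first of which has order $p$.
\end{theorem}

\begin{proof}
Choose $0<\tau<d$ with $\cost(\cS)<1+\tau$. Let $p>50$ be a prime with $d(p-40)\ge\tau(p+1)+7$. Lemma \ref{castle}(2) gives a tower $T=U\times\{1,\ldots,p\}$ with $U\neq\emptyset$ and $\mu(U)\ge1/(p+1)$. Fix a nonempty proper clopen set $V\subseteq U$. By Theorem \ref{corner}, there is a subgroup $\Lambda$ with at most $d(p-40)$ generators that is complete for $V$.

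Choose $b\equiv1\pmod{30}$ with $p-40<b\le p-10$. There are $d$ twisted cycles $w_1,\ldots,w_d$ on the levels $1,\ldots,b$ that together store all the generators of $\Lambda$. Put
$$t=(b+1\ \ b+2\ \ b+3)_V,\qquad t'=(b+4\ \cdots\ b+8)_{U\setminus V}.$$
Let $Z=(X\setminus T)\cup(U\times\{p\})$. By Lemma \ref{castle}(3), there is $s\in G_Z$ of finite order prime to $15b$ such that every $s$-orbit in $Z$ meets $U\times\{p\}$. Define
$$h_0=(1\ 2\ \cdots\ p)_U,\qquad h_1=w_1tt's,\qquad h_j=w_j\quad(2\le j\le d),$$
and let $H=\langle h_0,\ldots,h_d\rangle$.

The four factors of $h_1$ have disjoint supports and pairwise coprime orders, so each is a power of $h_1$. By Lemma \ref{jordan}, $H$ contains $\Alt(p)_V$ and $\Alt(p)_{U\setminus V}$. Theorem \ref{unpack} then gives $G_T\subseteq H$. The finitely many sets $s^jT$ cover $X$, and all of them contain the first level of $T$. Since $G_{s^jT}\subseteq H$ for each $j$, Lemma \ref{glue} gives $H=G$.
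\end{proof}

\subsection{Lower bound of the rank}

The lower bound does not need comparison. It adapts the measurable argument of \cite{KT,LM}.

\begin{theorem}\label{lower}
If $G$ is generated by $d$ elements, then $\cost(\cS)<d$.
\end{theorem}

\begin{proof}
We may assume that $\cM\neq\emptyset$. Let $h_1,\ldots,h_d$ generate $G$. They span $\cS$ by Lemma \ref{span}.

The boundary of the fixed set of each $g\in G$ is closed and nowhere dense, and the countable union of these boundaries is $G$-invariant. By the Baire category theorem, some $G$-orbit avoids this union. An element of $G$ that fixes a point of this orbit fixes a neighborhood of that point.

Form the graph on this orbit with an edge $(j,y)$ from $y$ to $h_jy$ for all $j$ and $y$. Since $G$ has torsion, some nonempty reduced word in $h_1,\ldots,h_d$ is trivial. So the graph contains a simple cycle, which may be a loop. Let $(j,y)$ be an edge of this cycle. The rest of the cycle is a path from $y$ to $h_jy$ that avoids this edge. Let $w$ be the word it spells.

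Since $w^{-1}h_j$ fixes $y$, we have $w=h_j$ on a clopen neighborhood $W$ of $y$. Shrinking $W$, we may assume that the path spelled by $w$ from any point of $W$ uses no edge $(j,z)$ with $z\in W$. So we still have a spanning set when $h_j$ is replaced by its restriction to $X\setminus W$. Therefore $\cost(\cS)\le d-\inf_\mu\mu(W)<d$.
\end{proof}

The group $G$ is not cyclic, so Theorems \ref{upper} and \ref{lower} give the following formula.

\begin{theorem}\label{rank}
Let $\cS$ be a minimal pseudogroup with comparison whose alternating full group $G$ is finitely generated. Then
$$\rank(G)=\max\{2,\lfloor\cost(\cS)\rfloor+1\}.$$
\end{theorem}

\begin{corollary}
Under the same hypotheses, $\rank(G^n)=\rank(G)$ for every $n\ge1$.
\end{corollary}

\begin{proof}
Let $r=\rank(G)$. Use Theorem \ref{upper} with $n$ different primes. This gives $n$ epimorphisms from the free group $F_r$ onto $G$ with distinct kernels. Since $G$ is simple and nonabelian, their product maps $F_r$ onto $G^n$, by the argument of P. Hall \cite{Hall}. The reverse inequality holds because $G$ is a quotient of $G^n$.
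\end{proof}

\begin{remark}\rm
Every value $r+1\ge2$ occurs in Theorem \ref{rank}. Let $K$ be the profinite completion of $F_r$, and let $W\subseteq K$ be an open set whose boundary consists of the identity alone. Restrict the clopen subsets of $K$ and the $F_r$-translates of $W$ to $K\setminus F_r$, and let $X$ be the Stone space of the Boolean algebra they generate. The action of $F_r$ on $X$ is free, since it factors onto $K$.

Each nonempty member of this algebra contains a nonempty clopen subset of $K$, and lies between two clopen subsets of $K$ with arbitrarily close Haar measures. Also, $F_r$ permutes the cosets of each open subgroup transitively. So the action is minimal, has a unique invariant probability measure, and has comparison.

The translates of $W$ separate the points of $X$. This is clear for two points over the same element of $K$. For points over $z\neq z'$, choose $\gamma\in F_r$ so that $\gamma z$ is close to the identity and on the side of $W$ opposite to $z^{-1}z'$. Thus $X$ is a subshift, and $G$ is finitely generated by Proposition \ref{nek}.

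By \cite{Ga}, in a free probability measure preserving action of $F_r$, the domains of any family that generates the orbit relation have total measure at least $r$. Hence $\cost(\cS)=r$ and $\rank(G)=r+1$.
\end{remark}

\section{Spread}

We now prescribe one of the two generators. Its support may be very small, so the other generator must carry both the matrix units and the stored elements. The prescribed element will only be used to connect the two.

\begin{theorem}\label{spread}
Let $\cS$ be a minimal pseudogroup with comparison whose alternating full group $G$ is finitely generated. The following are equivalent:
\begin{enumerate}
\item $G$ is $\frac32$-generated;
\item $\cost(\cS)\le1$;
\item for any nontrivial $g_1,\ldots,g_k\in G$, there is an element $h\in G$ of finite order with $\langle g_i,h\rangle=G$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is clear that (3) implies (1). Assume (1), and let $g$ be a nontrivial 3-cycle whose support has measure less than $\varepsilon$. If $\langle g,h\rangle=G$, then $h$ and the restriction of $g$ to its support span $\cS$. Hence $\cost(\cS)\le1+\varepsilon$, and (2) follows.

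Now assume (2). Let $g_1,\ldots,g_k$ be nontrivial, and put $g_0=1$.

\begin{claim}\label{regions}
There are nonempty clopen sets $N_1,\ldots,N_k$ such that:
\begin{enumerate}
\item[(i)] $g_jN_j\cap N_j=\emptyset$ for each $j$;
\item[(ii)] for each $j$ and $0\le i,i'\le k$, either $g_i=g_{i'}$ on $N_j$, or $g_iN_j\cap g_{i'}N_j=\emptyset$;
\item[(iii)] the sets $\bigcup_{i=0}^kg_iN_j$, for $1\le j\le k$, are pairwise disjoint.
\end{enumerate}
\end{claim}

{\it Proof of the claim.} All three properties persist when the sets are shrunk. Start with sets that satisfy (i). If $g_i$ and $g_{i'}$ differ somewhere on $N_j$, shrink $N_j$ around such a point so that its two images are disjoint. Doing this for each pair gives (ii). Next choose points $y_j\in N_j$ one after another so that the finite sets $\{g_iy_j:0\le i\le k\}$ are pairwise disjoint. Each choice has to avoid only finitely many points. Shrinking $N_j$ around $y_j$ gives (iii). This proves the claim.

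\vspace{0.2cm}
We next build a tower. Fix primes $q'>q>\max\{k,2\}$. Choose $a>0$ with $\mu(N_j)\ge a$ for all $j$, and then $\tau>0$ with $k(2k+3)\tau<a$.

For a large integer $n$, Lemma \ref{castle}(2) gives a nonempty clopen set $U$ with $1/(n+1)\le\mu(U)\le1/n$. Fix a nonempty proper clopen set $V\subseteq U$. By Theorem \ref{corner}, there is a subgroup $\Lambda=\langle\gamma_1,\ldots,\gamma_e\rangle$ that is complete for $V$, with $e\le\tau(n+1)+7$. Choose $b\equiv1\pmod{2qq'}$ with $k(e+1)\le b<k(e+1)+2qq'$, and put
$$n_0=b+q+q'+2k.$$
Then $n_0\le k\tau n+O(1)$. We may therefore fix $n$ so large that $(2k+3)n_0/n<a$.

By Lemma \ref{embed}(1), for each $j$ there is a set $\cA_j$ of $(2k+3)n_0$ maps in $\cS$ from $U$ into $N_j$ with pairwise disjoint ranges. Let $\cA=\bigcup_j\cA_j$. By Claim \ref{regions}, the distinct maps among the $g_i\alpha$, with $0\le i\le k$ and $\alpha\in\cA$, have pairwise disjoint ranges. They form a tower with base $U$, and we use the maps themselves as its indices. For $\alpha\in\cA$ we have the following facts.

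(F1) $g_i(u,\alpha)=(u,g_i\alpha)$ for all $u\in U$.

(F2) If $g_i\alpha\neq\alpha$, then $g_i\alpha\notin\cA$.

(F3) If $\alpha\in\cA_i$, then $g_i\alpha\neq\alpha$.

\vspace{0.1cm}
Choose four disjoint subsets of $\cA$, with $n_0$ members in all:
\begin{itemize}
\item a set $B$ with $b$ members, listed in $e+1$ consecutive blocks, each of which meets every $\cA_j$;
\item sets $Q$ and $Q'$ with $q$ and $q'$ members, each of which meets every $\cA_j$;
\item a set $D$ consisting of two members of each $\cA_j$.
\end{itemize}
The set
$$C_0=D\cup\{g_i\alpha:\ \alpha\in B\cup Q\cup Q'\cup D,\ 1\le i\le k,\ g_i\alpha\neq\alpha\}$$
has at most $(k+1)n_0$ members. By Bertrand's postulate there is a prime $p$ with $(k+1)n_0<p\le2(k+1)n_0$. Add unused members of $\cA_1$ to $C_0$ to obtain a set $C$ with exactly $p$ members. By (F2), the sets $C,B,Q,Q'$ are pairwise disjoint. By (F3),
\begin{equation}\label{anchor}
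g_i\alpha\in C\qquad\mbox{for all }\alpha\in\cA_i\cap(B\cup Q\cup Q'\cup D).
\end{equation}

Let $\pi,\rho,\rho'$ be cycles on $C,Q,Q'$. Let $w$ be the twisted cycle along the list $B$ whose twist is $\gamma_l$ on the step from the $l$-th block to the next, for $1\le l\le e$, and the identity on the steps inside each block. Put $T=U\times(C\cup B)$ and
$$Z=X\setminus\bigl(T\cup(V\times Q)\cup((U\setminus V)\times Q')\bigr).$$
The sets $Z_j=(U\setminus V)\times(Q\cap\cA_j)$ are disjoint nonempty clopen subsets of $Z$. By Lemma \ref{castle}(3), there is $s\in G_Z$ of finite order prime to $pbqq'$ such that every $s$-orbit in $Z$ meets every $Z_j$. Define
$$h=\pi_U\cdot w\cdot\rho_V\cdot\rho'_{U\setminus V}\cdot s.$$
The five factors belong to $G$ and have disjoint supports. Their orders are pairwise coprime, because $p>b$ and $p\ge q'+3$. So $h$ has finite order and each factor is a power of $h$.

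Fix $i\in\{1,\ldots,k\}$, and let $H=\langle g_i,h\rangle$.

\begin{claim}\label{units}
$H$ contains $\Alt(C\cup B)_W$ for $W=V$ and for $W=U\setminus V$.
\end{claim}

{\it Proof of the claim.} By (F1), $g_i\rho_Vg_i^{-1}$ is a $q$-cycle over $V$ on the levels $g_iQ$. These levels meet $C$ by (\ref{anchor}). Lemma \ref{jordan} gives $\Alt(C)_V\subseteq H$. In the same way, $\rho'$ gives $\Alt(C)_{U\setminus V}\subseteq H$.

Fix $W$, and let $\alpha,\alpha'$ be the two members of $D\cap\cA_i$. Call $\beta\in B$ \emph{attached} if $(\alpha\ \alpha'\ \beta)_W\in H$. If $\beta\in B\cap\cA_i$, then (\ref{anchor}) shows that $(g_i\alpha\ \ g_i\alpha'\ \ g_i\beta)_W\in H$. Conjugating by $g_i^{-1}$ and using (F1), we see that $\beta$ is attached. So every block of $B$ has an attached member.

The element $w$ fixes the levels in $C$ pointwise, and it preserves the $U$-coordinate on the steps inside a block. Conjugation by powers of $w$ therefore shows that every member of $B$ is attached. The cycles $(\alpha\ \alpha'\ \beta)$, together with $\Alt(C)$, generate $\Alt(C\cup B)$. This proves the claim.

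\vspace{0.2cm}
The element $w\in H$ stores $\gamma_1,\ldots,\gamma_e$ in the tower $T$. By Claim \ref{units} and Theorem \ref{unpack}, $G_T\subseteq H$. The set $g_i^{-1}T$ meets $T$, since it contains the levels in $D\cap\cA_i$. Hence $G_Y\subseteq H$ for $Y=T\cup g_i^{-1}T$, by Lemma \ref{glue}.

Every $h$-orbit outside $T$ is an orbit of $\rho_V$, $\rho'_{U\setminus V}$ or $s$. It therefore meets a level in $(Q\cup Q')\cap\cA_i$, and so it meets $Y$ by (\ref{anchor}). Thus the finitely many sets $h^jY$ cover $X$. All of them contain $T$, because $hT=T$. Lemma \ref{glue} now gives $H=G$.
\end{proof}

For the applications we recall a definition from \cite{Ma2}. A Hausdorff \'etale groupoid $\mathcal G$ with unit space $X$ is \emph{almost finite} if, for every compact $F\subseteq\mathcal G$ and $\varepsilon>0$, there is a compact open principal subgroupoid $\mathcal K\supseteq X$ with $|F\mathcal Kx\setminus\mathcal Kx|<\varepsilon|\mathcal Kx|$ for all $x\in X$. Almost finite groupoids have comparison \cite[Lemma 6.7]{Ma2}. Free actions on $X$ are almost finite when the acting group is $\mathbb Z^d$ \cite{Ma2}, and more generally when it is infinite and either of subexponential growth \cite{DZ} or elementary amenable \cite{KN}.

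\begin{corollary}
Each of the following simple groups has infinite spread. In particular, each is generated by two elements.
\begin{enumerate}
\item The commutator subgroup of the topological full group of an infinite minimal subshift over $\mathbb Z$.
\item The alternating full group of a minimal almost finite effective groupoid with unit space $X$, whenever this group is finitely generated. This includes the groups of free minimal subshifts over finitely generated infinite groups that are elementary amenable or of subexponential growth.
\item The alternating full group of a pseudogroup in which every nonempty clopen set contains a copy of $X$, whenever this group is finitely generated. This includes Thompson's group $V$, the simple Higman--Thompson groups and the Brin--Thompson groups.
\end{enumerate}
\end{corollary}

\begin{proof}
We verify the hypotheses and condition (2) of Theorem \ref{spread}.

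(1) By \cite{Ma1}, this commutator subgroup is generated by 3-cycles and is finitely generated. So it equals $G$. Comparison is \cite[Lemma 2.5]{GW}. The shift alone spans $\cS$, so $\cost(\cS)\le1$.

(2) Comparison was noted above. Let $h_1,\ldots,h_d$ generate $G$, let $F$ be the union of their bisections, and choose $\mathcal K$ for $F$ and $\varepsilon$. The groupoid $\mathcal K$ partitions $X$ into finitely many towers. Let $f$ be the product of their rotations.

The clopen set $D_j$ of points at which the germ of $h_j$ is not in $\mathcal K$ meets each $\mathcal K$-orbit in proportion less than $\varepsilon$. Hence $\mu(D_j)\le\varepsilon$. Outside $D_j$, the map $h_j$ is locally a power of $f$. So $f$ and the maps $h_j|_{D_j}$ span $\cS$, and $\cost(\cS)\le1+d\varepsilon$ for every $\varepsilon>0$. For subshifts, finite generation is given by Proposition \ref{nek}.

(3) Minimality and comparison are immediate. Since $X$ contains two disjoint copies of itself, $\cM$ is empty and $\cost(\cS)=0$.
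\end{proof}

\begin{remark}\rm
Comparison is used in Theorem \ref{upper} and in the implication from (2) to (3) in Theorem \ref{spread}. We do not know whether it can be dropped from these statements.
\end{remark}

\end{document}
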